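# Reality and Schur indices: the Schur indices of finite quasi-simple groups are at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that every irreducible character of a finite quasi-simple group has Schur index at most 2 over $\mathbb Q$. We prove the same bound for every finite reductive group, with no restriction on the characteristic, the field or the centre. The classical way to obtain this bound is to show that all elements are real, possibly up to an automorphism. That fails in exceptional groups, already in $G_2$. We show that it suffices to apply reality inside centralizers of semisimple elements, together with a symmetry of unipotent elements.

## 1. Introduction

Let $\chi$ be an irreducible complex character of a finite group $\Gamma$. Its *Schur index* $m(\chi)$ is the least degree of an extension of $\mathbb Q(\chi)$ over which $\chi$ can be realized. Every positive integer occurs as a Schur index, even for perfect groups [T3].

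Work of Feit, Gow, Ohmori, Turull and others led to the conjecture that $m(\chi)\le2$ when $\Gamma$ is quasi-simple. It is stated in this form in [T3], for simple groups in [Ge2], and for all finite groups of Lie type in [V]. We prove all three forms.

**Theorem A.** *Let $\mathbf G$ be a connected reductive group over $\overline{\mathbb F}_p$ and $F$ a Steinberg endomorphism of $\mathbf G$. Then $m(\chi)\le 2$ for every $\chi\in\operatorname{Irr}(\mathbf G^F)$.*

**Theorem B.** *Let $\Gamma$ be a finite quasi-simple group. Then $m(\chi)\le2$ for every $\chi\in\operatorname{Irr}(\Gamma)$.*

Equivalently, each simple component of the rational group algebra of such a group is a matrix algebra over a field or over a quaternion algebra.

### Previous results

- Feit computed the Schur indices of the sporadic groups and their covers [F1, F2], with corrections by Unger [U]. Turull treated the double covers of the alternating groups [T1].
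- The indices are known for $\mathrm{GL}_n(q)$ (Zelevinsky [Z]) and $\mathrm{SL}_n(q)$ (Turull [T2]). Gow bounded them for several families of classical groups [Go1, Go2]. For classical groups the bound 2 is also closely tied to the dualizing involutions of [MVW, Pr, AM].
- For exceptional groups, much is known about special characters. Ohmori studied regular and semisimple characters [O1, O3]. Lusztig [L2] and Geck [Ge1, Ge2, Ge3] studied unipotent characters.
- Ohmori [O2] announced upper bounds for the exceptional simple groups using generalized Gelfand–Graev characters. That method requires restrictions on the characteristic.

The main new cases are therefore arbitrary characters of the exceptional groups in arbitrary characteristic, and arbitrary reductive groups. We also treat the exceptional covering groups.

### The method

The Brauer–Speiser theorem gives $m(\chi)\le2$ when $\chi$ is real-valued. It is enough that some automorphism carries $\chi$ to $\bar\chi$. This is one representation-theoretic reason to study reality of conjugacy classes.

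Singh and Thakur [ST1] showed that semisimple and unipotent elements of $G_2(q)$, $q$ odd, are real, and they constructed non-real elements of mixed type. For a group such as $G_2(7)$, all of whose automorphisms are inner, no automorphism repairs this failure.

We work one prime $\ell$ at a time. The $\ell$-adic Schur indices are controlled by the normalizers of nontrivial cyclic $\ell$-subgroups $\langle z\rangle$.

- If $\ell\ne p$, the argument of [ST1, ST2] for reality of semisimple elements gives an automorphism inverting $z$. It acts as a dualizing automorphism on the centralizer of $z$, which is almost always of classical type.
- If $\ell=p$, a carefully chosen Springer map gives an element that acts on $\langle z\rangle$ and centralizes the relevant complement.

Theorem A uses no character tables and no computer calculation. Theorem B uses in addition the classification of finite simple groups, Feit's results on sporadic groups, and some normalizers in fourteen groups from the Atlas.

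## 2. Schur indices

Say that a finite group *satisfies* (Q) if $m(\chi)\le 2$ for all its irreducible characters. Fix embeddings $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$, write $m_\ell$ for the Schur index over $\mathbb Q_\ell$, and define $(\mathrm Q_\ell)$ in the same way.

If $K$ contains the values of $\chi$, let $[\chi]_K\in\operatorname{Br}(K)$ be the class of the corresponding simple component of $K\Gamma$. We use the following standard facts; see [Is, Chapters 8 and 10], [Y] and [U, §§2–4].

**(S1)** If $K$ is a number field containing $\mathbb Q(\chi)$, the Schur index of $\chi$ over $K$ is the order of $[\chi]_K$. It is the least common multiple of the local indices, and it divides $\chi(1)$.

**(S2)** The real and $2$-adic indices are at most 2. For odd $\ell$, $m_\ell(\chi)$ divides $\ell-1$. If $\ell\nmid|\Gamma|$, then $m_\ell(\chi)=1$.

**(S3)** A $K$-valued character is realizable over $K$ if and only if the multiplicity of each irreducible constituent is divisible by its Schur index over $K$.

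**(S4)** (Solomon) The trivial character is an integral combination of characters $\operatorname{Ind}_H^\Gamma1$ with $H$ quasi-elementary. This means that $H=\langle x\rangle\rtimes P$, where $P$ is an $r$-group for some prime $r$ and $x$ has order prime to $r$.

By (S1) and (S2), **(Q) holds if and only if $(\mathrm Q_\ell)$ holds for all primes $\ell\ge5$.**

We also recall the cocycle description of $[\chi]_K$. Let $V$ afford $\chi$ over $\bar K$. For $\sigma\in\operatorname{Gal}(\bar K/K)$ choose, continuously in $\sigma$, a $\sigma$-semilinear bijection $f_\sigma$ of $V$ commuting with $\Gamma$. Then $f_\sigma f_\tau=c(\sigma,\tau)f_{\sigma\tau}$ with scalars $c(\sigma,\tau)$, and $c$ represents $[\chi]_K$, up to a fixed sign convention.

**Lemma 2.1.**

*(a) If $\chi\circ\alpha=\bar\chi$ for some $\alpha\in\operatorname{Aut}(\Gamma)$, then $m(\chi)\le2$.*

*(b) If $\psi$ is an irreducible character obtained from $\chi$ by restriction or induction, then $[\psi]_K=[\chi]_K$ for $K\supseteq\mathbb Q(\chi)$. Hence $m(\chi)$ divides $m(\psi)$.*

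*(c) We have $[\chi\boxtimes\chi']_K=[\chi]_K+[\chi']_K$. Property (Q) passes to direct products and quotients.*

*Proof.* For (a), the map $g\mapsto\alpha(g)^{-1}$ induces a $\mathbb Q(\chi)$-linear anti-automorphism of the simple component of $\chi$. Its Brauer class therefore has order at most 2. For (b) and (c), restrict, induce or tensor the maps $f_\sigma$. The assertion on quotients is clear. ∎

**Lemma 2.2.** *For $i=1,2$ let $\varepsilon_i:\Gamma_i\to\{\pm1\}$ be a surjective homomorphism with kernel $\Gamma_i^0$. If $\Gamma_1,\Gamma_2,\Gamma_1^0,\Gamma_2^0$ satisfy (Q), so does*
$$\Gamma=\{(x,y)\in\Gamma_1\times\Gamma_2:\varepsilon_1(x)=\varepsilon_2(y)\}.$$

*Proof.* Let $\chi\in\operatorname{Irr}(\Gamma)$ lie over $\chi_1\boxtimes\chi_2\in\operatorname{Irr}(\Gamma_1^0\times\Gamma_2^0)$. If each $\chi_i$ is $\Gamma_i$-invariant, then $\chi$ restricts irreducibly to $\Gamma_1^0\times\Gamma_2^0$. If neither is invariant, then $\chi$ induces irreducibly to $\Gamma_1\times\Gamma_2$. Lemma 2.1 settles both cases.

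By symmetry we may now assume that $\chi_1$ extends to $\psi_1\in\operatorname{Irr}(\Gamma_1)$ and that $\psi_2=\operatorname{Ind}\chi_2$ is irreducible. Then $\chi=(\psi_1\boxtimes\psi_2)|_\Gamma$. Restricting to $\Gamma_1^0$ and $\Gamma_2^0$ shows that $\chi_1$ and $\psi_2$ take values in $K=\mathbb Q(\chi)$. Let $V_i$ afford $\psi_i$.

We have $\psi_1^\sigma=\psi_1\varepsilon_1^{\delta(\sigma)}$ for a homomorphism $\delta:\operatorname{Gal}(\bar K/K)\to\mathbb Z/2$. Choose $\sigma$-semilinear bijections $f_\sigma$ of $V_1$ with
$$f_\sigma x=\varepsilon_1(x)^{\delta(\sigma)}xf_\sigma\qquad(x\in\Gamma_1).$$
Their cocycle $c_1$ represents $[\chi_1]_K$. Choose $\sigma$-semilinear bijections $g_\sigma$ of $V_2$ commuting with $\Gamma_2$. Their cocycle $c_2$ represents $[\psi_2]_K$.

Let $J$ act as $+1$ and $-1$ on the two $\Gamma_2^0$-constituents of $V_2$. Then $Jy=\varepsilon_2(y)yJ$ for $y\in\Gamma_2$, and $g_\sigma J=\pm Jg_\sigma$. So the maps $f_\sigma\otimes g_\sigma J^{\delta(\sigma)}$ commute with $\Gamma$, and their cocycle takes the values $\pm c_1(\sigma,\tau)c_2(\sigma,\tau)$. Squaring gives $2[\chi]_K=2[\chi_1]_K+2[\psi_2]_K=0$. ∎

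## 3. Two local criteria

Fix a finite group $\Gamma$ and a prime $\ell\ge5$.

Call $H\le\Gamma$ *harmless* if $2f|_H$ is realizable over $\mathbb Q_\ell$ for every $\mathbb Q_\ell$-valued character $f$ of $\Gamma$. By (S3), $H$ is harmless if it lies in a subgroup of $\Gamma$ satisfying $(\mathrm Q_\ell)$.

A *test subgroup* is a quasi-elementary subgroup $H=\langle x\rangle\rtimes P$ such that $r$ divides $\ell-1$ and $\ell$ divides the order of $x$.

**Lemma 3.1.** *If every test subgroup is harmless, then $\Gamma$ satisfies $(\mathrm Q_\ell)$.*

*Proof.* The character degrees of $\langle x\rangle\rtimes P$ are powers of $r$. By (S1) and (S2), a quasi-elementary subgroup that is not a test subgroup has all $\ell$-adic indices equal to 1. So all quasi-elementary subgroups are harmless.

Let $f$ be the sum of the distinct Galois conjugates over $\mathbb Q_\ell$ of $\chi\in\operatorname{Irr}(\Gamma)$. By (S4), $2f$ is an integral combination of the realizable characters $\operatorname{Ind}_H^\Gamma(2f|_H)$. By (S3), $m_\ell(\chi)$ divides 2. ∎

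We use the following notation for a test subgroup. Write
$$H=D\rtimes E,$$
where $D=\langle z\rangle\ne1$ is the Sylow $\ell$-subgroup and $E$ is any complement. Identify the $\ell'$-part of $\operatorname{Aut}(D)$ with $\mu_{\ell-1}\subset\mathbb Z_\ell^\times$. For an $\ell'$-element $g$ normalizing $D$, define $a(g)\in\mu_{\ell-1}$ by $gzg^{-1}=z^{a(g)}$. Put $E_0=C_E(D)$. Then $a(E)\cong E/E_0$ is a cyclic $r$-group.

A nontrivial element of $\mu_{\ell-1}$ fixes no nontrivial character of $D$. Clifford theory therefore gives:

**(∗)** If $D\trianglelefteq N$ and $N/C_N(D)$ is an $\ell'$-group, the irreducible characters of $N$ that are nontrivial on $D$ are exactly the characters $\operatorname{Ind}_{C_N(D)}^N\varphi$ with $\varphi$ irreducible and nontrivial on $D$.

**Lemma 3.2.** *Suppose that $e\in N_\Gamma(D)$ centralizes $E$, that $e^{\ell-1}=1$, and that $\langle a(e)\rangle$ contains the square of every element of $a(E)$. Then $H$ is harmless. In particular, $H$ is harmless if $|a(E)|\le2$.*

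*Proof.* Replace $E$ by the $\ell'$-group $E\langle e\rangle$. Then $e$ is central in $E$, and $\langle a(e)\rangle$ has index at most 2 in $a(E)$. We show that $DE$ satisfies $(\mathrm Q_\ell)$. The computation is an easy case of Benard's formula [Be].

Let $\eta\in\operatorname{Irr}(DE)$. If $\eta$ is trivial on $D$, then $m_\ell(\eta)=1$ by (S2). Otherwise $\eta$ is induced from a character $\lambda\boxtimes\varphi$ of $D\times E_0$, and $\eta|_E=\operatorname{Ind}_{E_0}^E\varphi$. Since $E/E_0$ is cyclic, this restriction is multiplicity-free. If $\xi$ is one constituent, all constituents have the form $\xi a^j$.

Put $K=\mathbb Q_\ell(\eta)$. Each $\sigma\in\operatorname{Gal}(\bar K/K)$ sends $\xi$ to some $\xi a^j$. The scalar by which $e$ acts in $\xi$ lies in $\mu_{\ell-1}\subset K$, so $a(e)^j=1$. At most two characters $a^j$ of $E$ have this property. Thus $[K(\xi):K]\le2$.

By (S2), $\xi$ is realizable over $K(\xi)$. Since $\eta$ occurs once in $\operatorname{Ind}_E^{DE}\xi$, it too is realizable over $K(\xi)$. Hence $m_\ell(\eta)\le 2$. ∎

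**Lemma 3.3.** *Put $C=C_\Gamma(D)$ and $N=CE$.*

*(a) If $m(\operatorname{Ind}_C^N\varphi)\le2$ for every $\varphi\in\operatorname{Irr}(C)$ that is nontrivial on $D$, then $H$ is harmless.*

*(b) Any automorphism $\beta$ of $\Gamma$ normalizing $D$ normalizes $C$ and $N$. If $\varphi$ is as in (a) and $\varphi\circ\beta=\bar\varphi$, then $m(\operatorname{Ind}_C^N\varphi)\le2$.*

*Proof.* (a) Let $f$ be a $\mathbb Q_\ell$-valued character of $\Gamma$. Write $f|_N=f_0+f_1$, where $f_0$ collects the constituents trivial on $D$. Both summands are $\mathbb Q_\ell$-valued. By (∗) and (S3), $2f_1$ is realizable. The character $f_0|_H$ factors through the $\ell'$-group $H/D$, so it is realizable too.

(b) The automorphism $\beta$ acts trivially on $N_\Gamma(D)/C$, because $\operatorname{Aut}(D)$ is abelian. So it normalizes $N$. Now apply Lemma 2.1(a). ∎

## 4. Reality up to a Chevalley automorphism

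Algebraic groups are over $\overline{\mathbb F}_p$ and are identified with their groups of points. Let $\mathbf L$ be connected reductive with Steinberg endomorphism $F$. Put
$$\widehat L=\{g\in\mathbf L: g^{-1}F(g)\in Z(\mathbf L)\}.$$
By Lang's theorem, $g\mapsto g^{-1}F(g)$ induces an isomorphism $\widehat L/\mathbf L^F\cong Z(\mathbf L)$. The group $\widehat L$ is a torsion group that is finite modulo $Z(\mathbf L)$. By its irreducible characters we mean those of its finite-dimensional irreducible representations.

A *Chevalley automorphism* of $\mathbf L$ is an algebraic automorphism that commutes with $F$ and acts by inversion on some $F$-stable maximal torus. It inverts $Z(\mathbf L)$, hence also $\widehat L/\mathbf L^F$.

Every simple simply connected group has one. If $-1$ is in the Weyl group, conjugate by an $F$-fixed representative of $-1$. Otherwise $F$ is a Frobenius map. Choose an $F$-stable pinning, and compose the pinned automorphism $-w_0$ with conjugation by an $F$-fixed representative of $w_0$.

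The next lemma is the argument of [ST1, §6, Remark 2], with an automorphism allowed.

**Lemma 4.1.** *Let $\alpha$ be a Chevalley automorphism and $\mathbf T$ any $F$-stable maximal torus of $\mathbf L$. Then $\operatorname{ad}(h)\circ\alpha$ inverts $\mathbf T$ for some $h\in\mathbf L^F$.*

*Proof.* Maximal tori are conjugate, so such an $h$ exists in $\mathbf L$. The set of all such $h$ is an $F$-stable coset of $\mathbf T$. By Lang's theorem it contains an $F$-fixed point. ∎

Call $\mathbf L$ *classical* if $F$ is a Frobenius map and all components of $\mathbf L$ have type $A$, $B$, $C$ or $D$. This includes ${}^3D_4$. We use three results from Deligne–Lusztig theory.

**(L1)** [L1, Theorem 4.23] Suppose $Z(\mathbf L)$ is connected and $F$ is a Frobenius map. The Lusztig series $\mathcal E(\mathbf L^F,s)$ is in bijection with the unipotent characters of $C_{\mathbf L^*}(s)^F$. The bijection preserves multiplicities in corresponding Deligne–Lusztig characters, up to a sign depending only on $s$.

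**(L2)** [DM, §6], [GM, Theorem 4.4.23] The unipotent characters of a classical group are determined by their multiplicities in the Deligne–Lusztig characters. (For ${}^3D_4$, these multiplicities determine the degree, and the eight unipotent degrees are distinct.)

**(L3)** [DL, Proposition 7.10] Pullback along $\mathbf L^F\to\mathbf L_{\rm ad}^F$ is a bijection on unipotent characters.

Part (a) of the next proposition is essentially known; compare [AM].

**Proposition 4.2.** *Let $\alpha$ be a Chevalley automorphism of $\mathbf L$ and $\psi$ an irreducible character of $\widehat L$.*

*(a) If $\mathbf L$ is classical, then $\psi\circ\alpha=\bar\psi$.*

*(b) If $\mathbf L$ is simple and simply connected of type $E_6$, then either $\psi\circ\alpha=\bar\psi$, or $\psi|_{\mathbf L^F}$ is an irreducible unipotent character.*

*Proof.* Choose an $F$-stable maximal torus $\mathbf T$ and embed $\mathbf L$ in
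$$\tilde{\mathbf L}=(\mathbf L\times\mathbf T)/\{(c,c^{-1}):c\in Z(\mathbf L)\}.$$
The centre $\tilde{\mathbf Z}$ of this group is the image of $\mathbf T$, so it is connected. Extend $\alpha$ by inversion on the second factor. Lang's theorem gives $\widehat L\tilde{\mathbf Z}=\tilde{\mathbf L}^F\tilde{\mathbf Z}$.

Extend $\psi$ to this group by extending its central character to $\tilde{\mathbf Z}$. The restriction $\chi$ of the extension to $\tilde{\mathbf L}^F$ is irreducible. Since $\alpha$ inverts $\tilde{\mathbf Z}$, the equality $\chi\circ\alpha=\bar\chi$ implies $\psi\circ\alpha=\bar\psi$.

Lemma 4.1 shows that every Deligne–Lusztig character of $\tilde{\mathbf L}^F$ satisfies
$$R_{\mathbf T'}(\theta)\circ\alpha=R_{\mathbf T'}(\theta^{-1})=\overline{R_{\mathbf T'}(\theta)}.$$
So $\chi$ and $\overline{\chi\circ\alpha}$ have the same multiplicities in all these characters. In particular they lie in the same series, say that of $s$. By (L1) and (L2), they are equal if the centralizer of $s$ is classical.

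This always holds in (a). In (b) it holds unless $s$ is central. In that case $\chi$ is a unipotent character times a linear character, and (L3) shows that its restriction to the perfect group $\mathbf L^F$ is irreducible and unipotent. ∎

## 5. Reduction to the exceptional groups

A *simple pair* $(\mathbf S,F)$ is a simple simply connected group with a Steinberg endomorphism. Call it *exceptional* if it is not classical. Thus either $\mathbf S$ has type $G_2,F_4,E_6,E_7$ or $E_8$, or $\mathbf S^F$ is a Suzuki group.

Let $(\mathbf G,F)$ be as in Theorem A, and lift $F$ to the simply connected cover $\mathbf X$ of $[\mathbf G,\mathbf G]$. From each $F$-orbit of simple factors of $\mathbf X$, of length $k_i$ say, choose a factor $\mathbf S_i$. Put $F_i=F^{k_i}$. This gives simple pairs $(\mathbf S_i,F_i)$, $1\le i\le n$.

**Proposition 5.1.** *Suppose that $\mathbf S_i^{F_i}$ and $\widehat S_i$ satisfy (Q) whenever $(\mathbf S_i,F_i)$ is exceptional. Then $\mathbf G^F$ satisfies (Q).*

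*Proof.* **Step 1.** We show that $\mathbf G^F$ is a quotient of a group $\Gamma$ with
$$\prod_i\mathbf S_i^{F_i}\ \le\ \Gamma\ \le\ \Gamma^+:=\prod_i\widehat S_i\times A,\qquad A\text{ finite abelian}.\tag{1}$$

Let $\Gamma$ be the inverse image of $\mathbf G^F$ under the isogeny $\mathbf X\times Z(\mathbf G)^\circ\to\mathbf G$. It is finite, contains $\mathbf X^F$, and lies in $\widehat X\times A_0$ for a finite subgroup $A_0$ of $Z(\mathbf G)^\circ$.

Write $x_i$ for the $\mathbf S_i$-coordinate of $x\in\mathbf X$. The map $x\mapsto((x_i)_i,\,x^{-1}F(x))$ is an injective homomorphism $\widehat X\to\prod\widehat S_i\times Z(\mathbf X)$. It takes $\mathbf X^F$ onto $\prod\mathbf S_i^{F_i}\times1$. This gives (1).

**Step 2.** We prove by induction on $n$ that every group $\Gamma$ as in (1) satisfies (Q). The case $n=0$ is clear.

Suppose some exceptional pair has $|Z(\mathbf S_i)|\le2$. Let $\Gamma_2$ be the projection of $\Gamma$ to the remaining coordinates. Then $\Gamma$ is $\mathbf S_i^{F_i}\times\Gamma_2$, or $\widehat S_i\times\Gamma_2$, or a fibre product of $\widehat S_i$ and $\Gamma_2$ over $\{\pm1\}$. In the last case the two kernels are $\mathbf S_i^{F_i}$ and $\Gamma\cap\Gamma_2$. Both $\Gamma_2$ and $\Gamma\cap\Gamma_2$ have the form (1) with $n-1$ factors. Lemmas 2.1 and 2.2 finish this case.

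We may now assume that every pair is classical or of type $E_6$. Note that $\Gamma\trianglelefteq\Gamma^+$. Let $\chi\in\operatorname{Irr}(\Gamma)$ lie under $\psi=\psi_1\boxtimes\dots\boxtimes\psi_n\boxtimes\tau\in\operatorname{Irr}(\Gamma^+)$.

Suppose that, for some $\mathbf S_i$ of type $E_6$, the restriction $\rho$ of $\psi_i$ to $\mathbf S_i^{F_i}$ is irreducible and unipotent. By (L3), $\rho$ has a unique extension $\hat\rho$ to $\widehat S_i$ inflated from a unipotent character of the adjoint group $\widehat S_i/Z(\mathbf S_i)$. Galois conjugates of unipotent characters are unipotent, so
$$\mathbb Q(\hat\rho)=\mathbb Q(\rho)\subseteq K:=\mathbb Q(\chi).$$
By Gallagher's theorem, $\chi=\hat\rho\chi'$ for a unique $\chi'\in\operatorname{Irr}(\Gamma/\mathbf S_i^{F_i})$. By uniqueness, $\chi'$ takes values in $K$. The group $\Gamma/\mathbf S_i^{F_i}$ has the form (1) with $n-1$ factors. Hence $[\chi]_K=[\hat\rho]_K+[\chi']_K$ has order at most 2.

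Otherwise let $\alpha$ act on $\Gamma^+$ by a Chevalley automorphism on each $\widehat S_i$ and by inversion on $A$. It inverts $\Gamma^+/\prod\mathbf S_i^{F_i}$, so it preserves $\Gamma$. Proposition 4.2 gives $\psi\circ\alpha=\bar\psi$. By Clifford's theorem, $\chi\circ\alpha$ is $\Gamma^+$-conjugate to $\bar\chi$. Lemma 2.1(a) gives $m(\chi)\le2$. ∎

## 6. A symmetry of unipotent elements

The next proposition supplies the element required by Lemma 3.2 when $\ell=p$. Torus elements were used for related rationality questions by Gow and Ohmori; see also [Ge2, §2].

For $\zeta\in\mu_{p-1}\subset\mathbb Z_p^\times$, write $\bar\zeta$ for its image in $\mathbb F_p^\times$.

**Proposition 6.1.** *Let $\mathbf M$ be connected reductive in good characteristic $p\ge5$, with Frobenius map $F$. Let $u\in\mathbf M^F$ be unipotent. Let $E$ be a finite $p'$-group acting on $\mathbf M$ by algebraic automorphisms that commute with $F$ and normalize $\langle u\rangle$. Then for each $\zeta\in\mu_{p-1}$ there is $e\in\mathbf M^F$, fixed by $E$, with*
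$$e^{p-1}=1,\qquad eue^{-1}=u^{\zeta^2}.$$

We use two facts about a simple simply connected group $\mathbf X$ in good characteristic. A *Springer map* is an $\mathbf X$-equivariant bijective morphism from the unipotent variety to the nilpotent variety.

**(U1)** (Springer; Serre [Se].) Fix a regular unipotent element $u_0$. Springer maps exist, and $\kappa\mapsto\kappa(u_0)$ is a bijection from them to the regular nilpotent elements of $\operatorname{Lie}C_{\mathbf X}(u_0)$. For $\mathrm{SL}_n$, in any characteristic, they are the maps $1+Y\mapsto\sum_{i=1}^{n-1}c_iY^i$ with $c_1\neq0$.

**(U2)** [Ja, §§5.3, 5.9–5.11] A nilpotent element $Y$ has a canonically defined nonempty set $\Lambda(Y)$ of *associated cocharacters*, unchanged when $Y$ is rescaled. Each $\lambda\in\Lambda(Y)$ satisfies $\operatorname{Ad}(\lambda(t))Y=t^2Y$. The unipotent radical of $C_{\mathbf X}(Y)$ acts simply transitively on $\Lambda(Y)$.

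*Proof of Proposition 6.1.* We may assume $u\neq1$. The map to $\mathbf M$ from the simply connected cover of $[\mathbf M,\mathbf M]$ is bijective on unipotent elements, and $E$ and $F$ lift to this cover. So we may assume that $\mathbf M$ is a product of simple simply connected groups.

**Step 1: normalized Springer maps.** Let $\kappa$ be a Springer map of a simple factor, and let $\mathbf T\mathbf U$ be a Borel subgroup of that factor. A regular dominant cocharacter contracts $\mathbf U$ to $1$, so $\kappa(\mathbf U)\subseteq\operatorname{Lie}\mathbf U$.

Write $v\in\mathbf U$ as $\prod x_\gamma(v_\gamma)$, and use the basis $dx_\gamma(1)$ of $\operatorname{Lie}\mathbf U$. For a simple root $\beta$, the $\beta$-coordinate of $\kappa(v)$ is a polynomial of $\mathbf T$-weight $\beta$. It therefore equals $c_\beta v_\beta$ for a constant $c_\beta$.

For adjacent simple roots $\beta,\gamma$, the $(\beta+\gamma)$-coordinate of the equation $\operatorname{Ad}(v)\kappa(v)=\kappa(v)$ reads $\pm(c_\beta-c_\gamma)v_\beta v_\gamma=0$. So all $c_\beta$ equal one constant $c$. It is nonzero, since $\kappa$ takes regular elements to regular elements.

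Call $\kappa$ *normalized* if $c=1$. This is independent of the choices, and it can be achieved by rescaling.

An affine combination $\kappa$ of normalized Springer maps is again one. Indeed, for regular $u_0\in\mathbf U$, the element $\kappa(u_0)$ lies in $\operatorname{Lie}C(u_0)\cap\operatorname{Lie}\mathbf U$. Its simple-root coordinates are nonzero, so it is regular nilpotent. By (U1), $\kappa$ agrees with a Springer map on the dense class of $u_0$, hence everywhere.

**Step 2: averaging.** Let $\mathcal A$ be the set of products of normalized Springer maps of the simple factors of $\mathbf M$. It is a nonempty finite-dimensional affine space. Frobenius acts on it by $\kappa\mapsto F\kappa F^{-1}$, and $\mathcal A^F\neq\varnothing$ by Lang's theorem.

The group $E\times\mu_{p-1}$ acts affinely on $\mathcal A^F$ by
$$((g,\omega)\kappa)(v)=\bar\omega^{-1}\,dg\bigl(\kappa(g^{-1}(v)^\omega)\bigr).$$
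Normalization is preserved because $v\mapsto v^\omega$ multiplies the simple-root coordinates by $\bar\omega$. This group has order prime to $p$. Averaging over it gives a map $\kappa$ that commutes with $F$ and $E$ and satisfies
$$\kappa(v^\omega)=\bar\omega\,\kappa(v)\qquad(\omega\in\mu_{p-1}).\tag{2}$$

**Step 3: the element $e$.** Put $Y=\kappa(u)$. It is fixed by $F$. By (2), $E$ preserves the line through $Y$. Hence $E$ and $F$ act on $\Lambda(Y)$ and on the unipotent radical $\mathbf R$ of $C_{\mathbf M}(Y)$. Here $(F\lambda)(t^q)=F(\lambda(t))$, where $F$ defines an $\mathbb F_q$-structure.

By (U2) and Lang's theorem, $\Lambda(Y)^F$ is nonempty and the $p$-group $\mathbf R^F$ acts transitively on it. Glauberman's lemma [Is, Lemma 13.8] gives an $E$-fixed element $\lambda\in\Lambda(Y)^F$.

Put $e=\lambda(\bar\zeta)$. It is fixed by $F$ and $E$, and $e^{p-1}=1$. Finally,
$$\kappa(eue^{-1})=\bar\zeta^2Y=\kappa(u^{\zeta^2}),$$
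and $\kappa$ is injective. ∎

## 7. Proof of Theorem A

By Proposition 5.1, it remains to prove the following.

**Proposition 7.1.** *If $(\mathbf S,F)$ is an exceptional simple pair, then $\mathbf S^F$ and $\widehat S$ satisfy (Q).*

*Proof.* We use induction on $\dim\mathbf S$. By induction and Proposition 5.1:

**(I)** $\mathbf M^F$ satisfies (Q) for every proper $F$-stable connected reductive subgroup $\mathbf M$ of $\mathbf S$.

Let $\Gamma$ be $\mathbf S^F$ or $\widehat S$. Fix $\ell\ge5$ and a test subgroup $H=D\rtimes E$, with $D=\langle z\rangle$. By Lemma 3.1 it suffices to show that $H$ is harmless.

Since $|Z(\mathbf S)|\le3$, we have $z\in\mathbf S^F$. Conjugation by any element of $\widehat S$ commutes with $F$.

### The case $\ell=p$

Here $p\geq5$, so $F$ is a Frobenius map. If $p$ is good for $\mathbf S$, apply Proposition 6.1 to $\mathbf M=\mathbf S$ and $u=z$, with $\zeta$ a generator of $\mu_{p-1}$. Lemma 3.2 then shows that $H$ is harmless.

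The only other case is $\mathbf S=E_8$ with $p=5$. If $E_0=1$, then $E$ is cyclic of order dividing $p-1$. Apply Lemma 3.2 to a generator of $E$.

Suppose $E_0\ne1$. The group $H$ is supersolvable and $E_0\trianglelefteq H$. So $E_0$ contains a subgroup $\langle s\rangle$ of prime order that is normal in $H$. The element $s$ is semisimple. Thus $\mathbf M=C_{\mathbf S}(s)$ is a proper $F$-stable connected reductive subgroup, which contains $z$ and is normalized by $E$.

Since $\mathbf M$ has no component of type $E_8$, the prime 5 is good for it. Apply Proposition 6.1 to $\mathbf M$, and then Lemma 3.2.

### The case $\ell\ne p$

Put $\mathbf L=C_{\mathbf S}(z)$. As $\mathbf S$ is simply connected, this is a proper $F$-stable connected reductive subgroup. Put $C=\Gamma\cap\mathbf L$ and $N=CE$.

If $\ell$ is good for $\mathbf S$, then $\mathbf L$ is a Levi subgroup [CE, Proposition 13.16]. Otherwise $\mathbf S=E_8$ and $\ell=5$, and there are two possibilities.

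- If $\mathbf L$ is not semisimple, it lies in the proper Levi subgroup $C_{\mathbf S}(Z(\mathbf L)^\circ)$, for which 5 is good. So $\mathbf L$ is again a Levi subgroup.
- If $\mathbf L$ is semisimple, the Borel–de Siebenthal classification shows that it has type $A_4A_4$ and that $Z(\mathbf L)=D$ has order 5.

Choose an $F$-stable maximal torus $\mathbf T$ of $\mathbf L$. It contains $z$. By Lemma 4.1 there is a Chevalley automorphism $\alpha$ of $\mathbf S$ inverting $\mathbf T$. It normalizes $\Gamma$, $D$ and $\mathbf L$, and it restricts to a Chevalley automorphism of $\mathbf L$.

We distinguish four cases, which cover all possibilities.

**(i) $\mathbf L$ is a classical Levi subgroup.** We have $Z(\mathbf L)=Z(\mathbf S)Z(\mathbf L)^\circ$. Lang's theorem then gives $\widehat L=(\widehat S\cap\mathbf L)Z(\mathbf L)^\circ$. In particular $C\trianglelefteq\widehat L$.

Let $\varphi\in\operatorname{Irr}(C)$, and choose an irreducible character $\psi$ of $\widehat L$ above it. By Proposition 4.2(a), both $\varphi\circ\alpha$ and $\bar\varphi$ lie under $\bar\psi$. By Clifford's theorem, $\varphi\circ\alpha\circ\operatorname{ad}(g)=\bar\varphi$ for some $g\in\widehat S\cap\mathbf L$. The automorphism $\alpha\circ\operatorname{ad}(g)$ of $\Gamma$ normalizes $D$. By Lemma 3.3, $H$ is harmless.

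**(ii) $\mathbf S=E_8$ and $\mathbf L$ has type $A_4A_4$.** Now $C=\mathbf L^F$ is normal of index 5 in the finite group $\widehat L$. Let $\varphi\in\operatorname{Irr}(C)$ be nontrivial on $D$, and put $\eta=\operatorname{Ind}_C^N\varphi$. By Lemma 3.3(a) it suffices to show that $m(\eta)\le 2$.

If $\varphi$ extends to $\widehat L$, then $\varphi\circ\alpha=\bar\varphi$ by Proposition 4.2(a). Lemma 3.3(b) applies.

Otherwise $\psi=\operatorname{Ind}_C^{\widehat L}\varphi$ is irreducible, and $\psi\circ\alpha=\bar\psi$. The finite group $N'=\widehat LN$ is $\alpha$-stable, and $C_{N'}(D)=\widehat L$. By (∗), the character
$$\operatorname{Ind}_N^{N'}\eta=\operatorname{Ind}_{\widehat L}^{N'}\psi$$
is irreducible. Since $\alpha$ takes it to its complex conjugate, Lemma 2.1(a) and (b) give $m(\eta)\le2$.

**(iii) $F$ is a Frobenius map and $\mathbf L$ is a non-classical Levi subgroup.** Then $\mathbf L$ has type $E_6$ in $E_7$, or type $E_7$, $E_6A_1$ or $E_6$ in $E_8$.

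The group $a(E)\cong E/(E\cap\mathbf L)$ embeds in $N_{\mathbf S}(\mathbf L)/\mathbf L$, which acts faithfully on $Z(\mathbf L)^\circ$. If this torus has dimension 1, then $|a(E)|\le2$ and Lemma 3.2 applies.

There remains $E_6$ in $E_8$. The roots orthogonal to those of $\mathbf L$ form a system of type $A_2$. So $N_{\mathbf S}(\mathbf L)/\mathbf L$ embeds in $\operatorname{Aut}(A_2)$, the dihedral group of order 12. Since $a(E)$ is cyclic of prime-power order, either $|a(E)|\le2$, or the image of $E$ has order 3 and lies in the Weyl group of $A_2$.

In the first case Lemma 3.2 applies. In the second, $H\le\mathbf M^F$, where $\mathbf M\supset\mathbf L$ is the $F$-stable subgroup of type $E_6A_2$. Then (I) applies.

**(iv) $\mathbf S^F$ is a Suzuki or Ree group.** Here $\Gamma=\mathbf S^F$. Since $F$ interchanges root lengths, the proper Levi subgroup $\mathbf L$ has equally many long and short roots. So either $\mathbf L$ is a torus, or $\mathbf S=F_4$, $p=2$, and $\mathbf L$ has type $A_1\tilde A_1$ or $B_2$.

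For a torus or type $A_1\tilde A_1$, we have $C=Z(\mathbf L)^F\times X$ with $X=1$ or $X\cong\mathrm{SL}_2(2^k)$. The automorphism $\alpha$ inverts the first factor. It is inner on $X$, because it preserves each factor of the centreless group $[\mathbf L,\mathbf L]$ and commutes with $F$. All characters of $\mathrm{SL}_2(2^k)$ are real. Hence $\varphi\circ\alpha=\bar\varphi$ for every $\varphi\in\operatorname{Irr}(C)$, and Lemma 3.3 applies.

For type $B_2$, the roots orthogonal to those of $\mathbf L$ form a second system of type $B_2$. The structure constants between the two systems are $0$ or $\pm2$. In characteristic 2 they therefore generate commuting subgroups. Their product is an $F$-stable subgroup $\mathbf M\supset\mathbf L$ of type $B_2B_2$.

The group $N_{\mathbf S}(\mathbf L)/\mathbf L$ acts faithfully, by isometries, on the second system. So it lies in the Weyl group of that system. Thus $H\le\mathbf M^F$, and (I) applies. ∎

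This proves Theorem A.

## 8. Proof of Theorem B

It suffices to treat the universal covering group $\Gamma$ of each nonabelian simple group $\bar\Gamma=\Gamma/Z$.

For sporadic groups, (Q) follows from the complete lists of Schur indices in [F1, F2]; see also [U].

For $2.A_n$ see [T1], or argue as follows. Let $g\in2.A_n$, and write $-1$ for the central involution. Then $g^{-1}$ is conjugate in $2.S_n$ to $\pm g$. By Schur's description of the classes, either $g$ is conjugate to $-g$, or one of $\pm g$ has odd order. In both cases $g$ is real in $2.S_n$. So each irreducible character of $2.A_n$ is $2.S_n$-conjugate to its complex conjugate, and Lemma 2.1(a) applies.

By the classification and the list of Schur multipliers [GLS, §6.1], every other universal covering group has the form $\mathbf S^F$, except for the fourteen below. The table lists the primes $\ell\ge5$ dividing $|\bar\Gamma|$, together with the centralizer orders in $\bar\Gamma$ of elements of order $\ell$ [Atlas]. In these groups every nontrivial $\ell$-element has order $\ell$.

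| $\bar\Gamma$ | $Z$ | $\ell$ with centralizer of order $\ell$ | other $\ell$ (centralizer orders) |
|---|---|---|---|
| $A_6$ | $6$ | 5 | |
| $A_7$ | $6$ | 5, 7 | |
| $L_3(4)$ | $4^2\times3$ | 5, 7 | |
| $U_4(3)$ | $4\times3^2$ | 5, 7 | |
| $Sz(8)$ | $2^2$ | 5, 7, 13 | |
| $G_2(3)$ | $3$ | 7, 13 | |
| $Sp_6(2)$ | $2$ | 7 | 5 (30) |
| $U_6(2)$ | $2^2\times3$ | 7, 11 | 5 (30) |
| $\Omega_8^+(2)$ | $2^2$ | 7 | 5 (300) |
| $\Omega_7(3)$ | $6$ | 13 | 5 (120), 7 (14) |
| $G_2(4)$ | $2$ | 13 | 5 (300), 7 (21) |
| ${}^2F_4(2)'$ | $1$ | 13 | 5 (50) |
| $F_4(2)$ | $2$ | 13, 17 | 5 (3600), 7 (1176) |
| ${}^2E_6(2)$ | $2^2\times3$ | 13, 17, 19 | 5 (100800), 7 (141120 or 1176), 11 (66) |

Let $H=\langle x\rangle\rtimes P=D\rtimes E$ be a test subgroup, with $P$ an $r$-group. We verify the hypothesis of Lemma 3.2. We may assume $|a(E)|\ge3$.

We usually find a subgroup $B$ with $H\le D\rtimes B$, take $E=H\cap B$, and find $e$ in the centre of $B$. Write $Z=Z_r\times Z_{r'}$, and let $\bar N$ be the normalizer in $\bar\Gamma$ of the image of $D$.

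### 8.1. Centralizer of order $\ell$, or $\Omega_7(3)$ with $\ell=7$

Here $C_\Gamma(D)=D\times Z_r\times Y$, where $Y$ is abelian of order prime to $\ell r$. Let $Q\ge P$ be a Sylow $r$-subgroup of $N_\Gamma(D)$. Then $Q/Z_r$ is cyclic, of order $n$ dividing $\ell-1$. So $Q$ is abelian.

The group $Q$ centralizes $Y$. Indeed, $Y$ is central except for $\Omega_7(3)$ with $\ell=7$, where $r=3$, $|Y|=4$ and $|Y\cap Z|=2$. Thus $H\le D\rtimes B$ with $B=Y\times Q$ abelian.

There is an automorphism $\beta$ of $\Gamma$ inverting $Z_r$:

- If $Z_r$ has exponent at most 2, take the identity.
- For $r=3$, and for $r=2$ in $U_4(3)$, there is an outer automorphism with this property [GLS, §6.3], [Atlas].
- The case $r=2$ in $L_3(4)$ does not arise, because there $\bar N$ is $5{:}2$ or $7{:}3$.

Since $D$ is a Sylow subgroup of $\Gamma$, we may adjust $\beta$ by an inner automorphism so that it normalizes $D$ and $Q$. It then acts trivially on $Q/Z_r$.

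Let $g$ generate $Q$ modulo $Z_r$, and put $e=g\beta(g)$. Then $a(e)=a(g)^2$ and $e^n=g^n\beta(g^n)=1$, as required.

### 8.2. The other cases with $\ell=7$ or $11$

Here $(\ell,r)$ is $(7,3)$ or $(11,5)$. In $\Gamma/Z_{r'}$, the centralizer of $D$, extended by the automorphism of $D$ of order $r$, is a direct product $(\ell{:}r)\times X$. This follows by comparing the orders in the table with these subgroups:

| $\Gamma/Z_{r'}$ | $\ell$ | subgroup | $X$ |
|---|---|---|---|
| $G_2(4)$ | 7 | $SL_3(4)$ | $3$ |
| $F_4(2)$ | 7 | $L_3(2)\times L_3(2)$ | $L_3(2)$ |
| $3.{}^2E_6(2)$ | 7 | $L_3(2)\times SL_3(4)$ | $SL_3(4)$ or $L_3(2)\times3$ |
| ${}^2E_6(2)$ | 11 | $U_6(2)\times S_3$ | $S_3$ |

The product $(\ell{:}r)\times X$ contains the image of $H$. Let $B$ be the inverse image of $r\times X$. Since $r\nmid|Z_{r'}|$, a generator of the first factor lifts to a central element $e$ of $B$ of order $r$. This $e$ has the required properties.

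### 8.3. The other cases with $\ell=5$

Here $r=2$ and $|a(E)|=4$. This excludes $G_2(4)$, where $\bar N=D_{10}\times A_5$. It suffices to find $e\in N_\Gamma(D)$ centralizing $E$, with $e^4=1$ and $a(e)\ne1$. In all remaining groups $Z_2$ has exponent at most 2.

**The groups $Sp_6(2)$, $U_6(2)$, $F_4(2)$.** We have $\bar N=(5{:}4)\times X$, with $X=S_3,S_3,S_6$ respectively. This is seen inside $S_6\times S_3\le Sp_6(2)\le U_6(2)$ and $S_6\times S_6\le F_4(2)$.

Let $B$ be the inverse image of $4\times X$. Let $f$ be a 2-element lifting a generator of the first factor. Then $b\mapsto[f,b]$ is a homomorphism $B\to Z_2$. So $e=f^2$ is central in $B$, and it satisfies $e^4=1$ and $a(e)=-1$.

**The groups $\Omega_8^+(2)$, ${}^2E_6(2)$.** Here $\bar N$ consists of the pairs of equal sign in $(5{:}4)\times S_k\le S_5\times S_k$, with $k=5,8$ respectively. This follows from $O_4^-(2)\cong S_5$, $O_6^+(2)\cong S_8$ and $\Omega_{10}^-(2)\le{}^2E_6(2)$. The three classes of elements of order 5 in $\Omega_8^+(2)$ are permuted by triality.

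Let $f$ be a 2-element lifting a pair (4-cycle, transposition). Let $B$ be generated by $f$ and the inverse image of $A_k$. The image of $e=f^2$ centralizes $A_k$. Since $A_k$ is perfect, $e$ centralizes the inverse image of $A_k$. Again $e$ is central in $B$, with $e^4=1$ and $a(e)=-1$.

**The group $\Omega_7(3)$.** The natural module splits under $D$ into a 4-dimensional space of minus type and a fixed 3-space. So the normalizer in $SO_7(3)$ is isomorphic to $2\times(5{:}4)\times SO_3(3)$.

Lift a generator of the factor 4 to $f\in\mathrm{Spin}_7(\overline{\mathbb F}_3)$. It commutes up to sign with all lifts of $2\times4\times SO_3(3)$, and Frobenius sends it to $\pm f$. Hence $f^2$ lies in $\mathrm{Spin}_7(3)=\Gamma/Z_3$, centralizes those lifts, and has order dividing 4. Let $e$ be its unique lift to a 2-element of $\Gamma$, and let $B$ be the inverse image of $\Omega_7(3)\cap(2\times4\times SO_3(3))$.

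**The Tits group.** The centralizer of $D$ has order 50. So $H=D\rtimes P$, and $H$ lies in the Sylow 5-normalizer $5^2{:}4A_4$. The group $P$ lies in a complement $4A_4$. The centre of this complement has order 4 and acts on $5^2$ as the group of scalars. Take $E=P$ and let $e$ generate this centre.

Every test subgroup is thus harmless. Theorem B follows from Lemma 3.1. ∎

## 9. Sharpness

The value 2 is attained, for example by the characters of degree 2 of $\mathrm{SL}_2(5)$.

Theorem B does not extend to almost simple groups. Let $\Gamma=\mathrm{SL}_2(512)\rtimes C_9$, where $C_9$ acts by field automorphisms. The normalizer of a Borel subgroup has the nonabelian quotient $C_7\rtimes C_9$. A faithful irreducible character $\eta$ of this quotient has Schur index 3 (see [U, §2]).

The character $\operatorname{Ind}^\Gamma\eta$ restricts to $\mathrm{SL}_2(512)$ as a sum of three distinct irreducible principal series characters, which $C_9$ permutes transitively. So it is irreducible, and by Lemma 2.1(b) its Schur index is divisible by 3.
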